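\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage[capitalize,noabbrev]{cleveref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\F}{\mathrm F}
\renewcommand{\Pr}{\mb P}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\title{Smoothed analysis for graph matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Graph matching, or network alignment, is the noisy form of graph isomorphism: given a graph and a relabelled copy in which some edges have been altered, one must recover the relabelling. Polynomial-time algorithms that withstand a constant noise rate have so far been confined to particular random graph models. Anastos, Kwan and Moore proved that, without noise, a slight random perturbation makes \emph{every} graph easy, and asked how far this extends to graph matching.

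We answer their question. Let $G$ arise from an arbitrary, unknown $n$-vertex graph by flipping each pair with probability $p$, where $C\log n/n\le p\le 1/2$. We give a polynomial-time algorithm which, with high probability, recovers the relabelling exactly even if a small constant fraction of the perturbation is redrawn in the copy. The noise may also be adversarial: it is enough that at most $\eps np$ pairs are altered at each vertex and that most degrees move by at most $\eps\sqrt{np}$. The perturbation probability and the number of alterations are both optimal up to constant factors. The algorithm solves a standard semidefinite relaxation, followed by some linear programs. Its analysis rests on a spectral gap for the tensor square of an arbitrary delocalised matrix whose coordinates carry a few random bits each.
\end{abstract}
\maketitle

\section{Introduction}

Suppose that a graph $H$ was made from a graph $G$ by renaming the vertices and then altering a few edges. Can we work out how the vertices were renamed? If no edges were altered, this is the graph isomorphism problem. It can be solved in quasipolynomial time by a theorem of Babai~\cite{Bab16}, and the running time has recently been lowered to $n^{O(\log n)}$ and even slightly below~\cite{HJ,sublog}. With alterations it is known as \emph{graph matching} or \emph{network alignment}, and this is the form in which it arises when one compares protein networks or de-anonymises social networks. Noise makes the problem much harder. Finding a best alignment is NP-hard, and O'Donnell, Wright, Wu and Zhou~\cite{OWWZ} showed that even linearly many rounds of the sum-of-squares hierarchy cannot tell nearly isomorphic graphs from very different ones.

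Most of the theory therefore concerns random inputs. The basic model, due to Pedarsani and Grossglauser~\cite{PG}, is a \emph{$\rho$-correlated pair} $(R,R')$ of $\mb G(n,p)$ random graphs: different pairs of vertices behave independently, and for each pair the indicators of its presence in $R$ and in $R'$ have mean $p$ and correlation $\rho$. Early algorithms needed either quasipolynomial time~\cite{BCLSS} or noise $1-\rho$ tending to zero~\cite{DMWX,FMWX}. Mao, Rudelson and Tikhomirov~\cite{MRT} reached a constant noise rate in polynomial time for sparse graphs. Mao, Wu, Xu and Yu~\cite{MWXY} then handled all $\rho^2$ above Otter's constant $0.338\ldots$, and Ding and Li~\cite{DL} handled every constant $\rho>0$ when $np\ge n^{\Omega(1)}$. Constant noise has since been treated in some other specific models, such as stochastic block models~\cite{CR} and dense geometric graphs~\cite{HJLL}. These analyses all depend on the precise distribution of the input.

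\subsection{Smoothed analysis}
The \emph{smoothed analysis} of Spielman and Teng~\cite{ST04} asks for much more: an adversary picks the input, and only a small random perturbation is applied afterwards. Write $G\triangle G'$ for the symmetric difference of two graphs. Extending a classical result of Babai, Erd\H os and Selkow~\cite{BES}, Anastos, Kwan and Moore proved the following\footnote{``Whp'' means with probability $1-o(1)$ as $n\to\infty$. All such estimates in this paper are uniform over the base graph and over $p$.} for the noiseless problem.

\begin{theorem}[{\cite[Theorem~1.2]{AKM}}]\label{thm:AKM}
Fix $\eps>0$, let $(1+\eps)\log n/n\le p\le 1/2$ and let $R\sim\mb G(n,p)$. For every $n$-vertex graph $G_0$, whp colour refinement gives distinct colours to all vertices of $G_0\triangle R$.
\end{theorem}

Their method relies on exact equalities between neighbour counts, and a single altered edge can change every colour. They raised the question of a smoothed analysis for network alignment~\cite[Section~1.4]{AKM}. We show that a constant rate of noise can be tolerated, for every base graph and, up to the constant factor, throughout the range of \cref{thm:AKM}.

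\begin{theorem}\label{thm:random}
There are constants $C,\eps>0$ and a deterministic polynomial-time algorithm with the following property. Let $C\log n/n\le p\le1/2$, let $G_0$ be any graph on $\{1,\dots,n\}$, and let $\pi$ be any permutation. Let $(R,R')$ be a $\rho$-correlated pair of $\mb G(n,p)$ random graphs with $\rho\ge1-\eps$. Given only $p$ and the graphs
\[G=G_0\triangle R,\qquad H=\pi(G_0\triangle R'),\]
the algorithm outputs $\pi$ whp.
\end{theorem}

Nothing is assumed about $G_0$, and the algorithm does not know it. It may be highly symmetric, it may contain hard instances, and it may have $\Theta(n^2)$ edges, among which the $O(n\log n)$ random flips are hidden.

\subsection{Adversarial noise}
\cref{thm:random} is a consequence of a stronger result, in which the noise is chosen by an adversary who has seen the perturbation.

\begin{definition}\label{def:copy}
Say that $H$ is an \emph{$(\eps,d)$-copy of $G$ via $\pi$} if
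\begin{enumerate}
\item[\textbf{A1}] $G\triangle\pi^{-1}(H)$ has at most $\eps dn$ edges, and
\item[\textbf{A2}] $|\deg_G(u)-\deg_H(\pi(u))|\le\eps\sqrt d$ for all but at most $\eps n$ vertices $u$.
\end{enumerate}
The copy is \emph{uniform} if, in addition, $G\triangle\pi^{-1}(H)$ has maximum degree at most $\eps d$.
\end{definition}

\begin{theorem}\label{thm:exact}
There are constants $C,\eps>0$ and a deterministic polynomial-time algorithm with the following property. Let $C\log n/n\le p\le1/2$, let $G_0$ be any graph on $\{1,\dots,n\}$, and let $R\sim\mb G(n,p)$. Then whp $G=G_0\triangle R$ is such that, for every $H$ and $\pi$ for which $H$ is a uniform $(\eps,np)$-copy of $G$ via $\pi$, the algorithm outputs $\pi$ on input $(p,G,H)$.
\end{theorem}

For example, the adversary may rewire $\eps np$ pairs at every vertex in any way that preserves degrees. Apart from the values of $C$ and $\eps$, neither the bound on $p$ nor the bound on the number of alterations can be improved, even for empty $G_0$. If $p\le0.9\log n/n$, then whp $G$ has several isolated vertices. If $4np$ alterations per vertex are allowed, then the adversary can exchange two vertices.

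Without uniformity the adversary can erase some vertices altogether, so exact recovery is impossible. We can still recover nearly all of $\pi$.

\begin{theorem}\label{thm:almost}
For every $\gamma>0$ there are $C,\eps>0$ and a deterministic polynomial-time algorithm with the following property. For $p$ and $G$ as in \cref{thm:exact}, whp, for every $H$ and $\pi$ for which $H$ is an $(\eps,np)$-copy of $G$ via $\pi$, the algorithm outputs on input $(p,G,H)$ a map that agrees with $\pi$ on at least $(1-\gamma)n$ vertices.
\end{theorem}

These theorems apply to every random graph with independent edges whose edge probabilities lie in $[p,1-p]$, since such a graph has the form $G_0\triangle R$ for a random $G_0$ independent of $R$. The closest earlier result for unstructured edge probabilities is due to Ding, Fei and Wang~\cite{DFW}. They need degrees of order at least $\log^2n$ and correlation $1-O(\log^{-2}n)$. Their noise scales with the individual edge probabilities, so their result and ours are not nested.

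To our knowledge, \cref{thm:exact,thm:almost} are new even for empty $G_0$. Adversarial corruption of vertices was studied information-theoretically by Ameen and Hajek~\cite{AH}, and Li~\cite{Li} gave an efficient algorithm for dense graphs in which a submatrix on $n/(\log n)^{20}$ vertices is corrupted. Also, \cref{thm:almost} is proved by rounding a convex relaxation, whereas earlier guarantees for convex relaxations~\cite{FMWX,MVVW} require vanishing noise. On the other hand, our $\eps$ is small, and for correlated Erd\H os--R\'enyi graphs the algorithms of~\cite{MWXY,DL} tolerate more random noise than ours.

\subsection{Key proof ideas}
Throughout this outline $d=np$, and $\pi$ is the identity.

\subsubsection{Approximate symmetries}
We minimise the number of disagreements over a semidefinite relaxation of the set of permutations, with a penalty for matching vertices of noticeably different degrees. A minimiser is a fractional approximate automorphism of $G$, and we must show that it is close to the identity. Suppose that a permutation matrix nearly preserves a symmetric matrix $S$. Viewed as a vector indexed by pairs of vertices, it then has a large quadratic form with respect to $S\otimes S$. It is also mostly supported on pairs of vertices with similar degrees. So it suffices to show that $S\otimes S$ has small norm on pairs of \emph{distinct} vertices with similar degrees.

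\subsubsection{Taming the base graph}
The adjacency matrix is a poor choice for $S$, because $G_0$ may have huge eigenvalues on many different scales. Instead, we take its Euclidean projection onto the convex set of matrices with small operator norm and small entries. Every fractional permutation maps this set into itself, which implies that the projection inherits all approximate symmetries. This is an instance of Ouhabaz's invariance criterion for Dirichlet forms~\cite{Ouh}.

We also need the projection to be large. If it were small, then convex duality would write the adjacency matrix as a small matrix plus a low-rank matrix plus a sparse matrix, much as in~\cite{CSPW}. A packing argument shows that randomly perturbed graphs are too rigid, in the sense of Valiant~\cite{Val}, for this to happen. The projection is used only in the analysis.

\subsubsection{A spectral gap from a few random bits}
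As in~\cite{AKM}, we hold back a small part of the perturbation. It is independent of $S$, and it makes the degrees behave like independent random labels. Only a bounded number of bits of each label survive the noise. Alternating such weak labels with a matrix is also the source of the amplification in~\cite{DL,HJLL}, where it is analysed for particular random matrices. We need an operator-norm bound for an arbitrary $S$, with no logarithmic loss.

This resembles the random paving theorem of Bourgain and Tzafriri~\cite{BT} (see also~\cite{Tro}), but here the selected coordinates are pairs and are highly dependent. We regard the labels as operators on a space of low-degree functions, in the spirit of the norm estimates for free products in~\cite{HP}. This reduces the problem to submatrices on $O(\log n)$ vertices. Those can still have large norm when $d=O(\log n)$, so we apply the same argument once more, locally, to control them.

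\subsubsection{Spreading and cleaning up}
The spectral gap pins down a positive fraction of the vertices, and the held-back edges then pin down almost all the others. To correct the remaining errors we cannot simply count disagreements, since a few wrongly matched vertices may have far more edges in $G_0$ than in $R$. We use a linear program which may discount a small set of vertices, and show that each use halves the number of errors.

\subsection{Further directions}
We do not know whether \textbf{A2} can be dropped. The most promising range seems to be $np\ge n^{\Omega(1)}$. It would also be interesting to prove \cref{thm:almost} for $p\ge C/n$, in analogy with~\cite[Theorem~1.3]{AKM}. Finally, one can ask for a faster algorithm, and whether Otter's constant remains the relevant threshold when the base graph is arbitrary.

\subsection{Notation}
We write $V=\{1,\dots,n\}$ and $d=np$, and take $p$ to be rational. For matrices, $\|\cdot\|$ is the operator norm, $\|\cdot\|_\F$ is the Frobenius norm and $\langle\cdot,\cdot\rangle$ is the trace inner product. We write $S_J$ for the principal submatrix of $S$ on $J$. Vectors indexed by $V\times V$ are identified with matrices, so for symmetric $S$ the operator $S\otimes S$ sends $F$ to $SFS$. The \emph{projection onto} a set of pairs is the corresponding coordinate projection, and $\Pi_J$ is the projection onto $J\times J$. Constants implicit in $O(\cdot)$ are absolute unless a subscript indicates otherwise, $n$ is large in terms of all fixed parameters, and logarithms are natural.

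\subsection{Organisation of the paper}
\cref{sec:prelim} collects probabilistic tools and introduces the relaxation. \cref{sec:projection} studies the projected adjacency matrix, and \cref{sec:gap} proves the spectral gap. We deduce \cref{thm:almost} in \cref{sec:almost}, and \cref{thm:random,thm:exact} in \cref{sec:exact}.

\section{Basic notions and preliminary lemmas}\label{sec:prelim}

In proving \cref{thm:exact,thm:almost} we may assume that $p\le1/16$. Indeed, for larger $p$ we can write $R$ as the symmetric difference of a $\mb G(n,1/16)$ and an independent binomial random graph, and absorb the latter into $G_0$. Moreover, an $(\eps/8,np)$-copy is an $(\eps,n/16)$-copy, and likewise for uniform copies. We assume $p\le1/16$ until the proof of \cref{thm:random}.

\subsection{Probabilistic estimates}
We use two forms of the Chernoff bound. If $Z$ is a sum of independent $[0,2]$-valued variables and $\mb EZ\ge\mu$, then $\Pr[Z\le\mu/2]\le e^{-\mu/16}$. If $Z$ is a sum of independent Bernoulli variables and $\mb EZ\le\mu$, then $\Pr[Z\ge2\mu]\le e^{-\mu/3}$.

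If a sum $Z$ of independent Bernoulli variables has variance $s^2>0$, then $|\mb Ee^{itZ}|\le e^{-s^2(1-\cos t)}$. Fourier inversion therefore gives
\begin{equation}\label{eq:LO}
\max_z\Pr[Z=z]=O(1/s).
\end{equation}
We also need the following spectral bound.

\begin{theorem}[{Lei and Rinaldo~\cite[Theorem~5.2]{LR}}]\label{thm:LR}
There is an absolute constant $C_0$ with the following property. Let $M$ be the adjacency matrix of a random graph on $V$ whose edges appear independently, each with probability at most $D/n$, where $D\ge\log n$. Then whp $\|M-\mb EM\|\le C_0\sqrt D$.
\end{theorem}

The next lemma says that any two vertices are distinguished either by many vertices, or by many of the random neighbours of the first. The weights $\nu$ treat both cases at once.

\begin{lemma}\label{lem:separation}
Fix a graph $G_1$ on $V$ and a set $U\subseteq V$. Let $R\sim\mb G(n,q)$, where $q\le1/2$ and $q|U|\ge200\log n$, and let $A$ be the adjacency matrix of $G_1\triangle R$. Put $\nu(u,w)=q+\mathbf 1[uw\in R]$. Then whp, for all distinct $u,v\in V$,
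\[\sum_{w\in V}\nu(u,w)\le3qn\qquad\text{and}\qquad\sum_{w\in U}\nu(u,w)\,|A_{uw}-A_{vw}|\ge q|U|/5.\]
\end{lemma}
\begin{proof}
The first inequality follows from the Chernoff bound. For the second, condition on the edges of $R$ at $v$. The terms with $w\notin\{u,v\}$ are then independent and lie in $[0,2]$. Each is equal either to $(1+q)\mathbf 1[uw\in R]$ or to $q\mathbf 1[uw\notin R]$, so it has mean at least $q/2$. The sum thus has mean at least $0.45q|U|$, and the inequality fails with probability at most $n^{-5}$. Take a union bound over $u,v$.
\end{proof}

\subsection{The semidefinite relaxation}
We use a form of the doubly nonnegative relaxation of the quadratic assignment problem, which goes back to Zhao, Karisch, Rendl and Wolkowicz~\cite{ZKRW}.

\begin{definition}
A \emph{pseudo-permutation} is a symmetric, positive semidefinite, entrywise nonnegative matrix $Y$, with rows and columns indexed by $V\times V$, which satisfies the following conditions. The matrix $X$ defined by $X(u,v)=Y(uv,uv)$ is doubly stochastic, and for all $u,v,w,x\in V$,
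\begin{equation}\label{eq:marginals}
\sum_{x'}Y(uv,wx')=\sum_{w'}Y(uv,w'x)=X(u,v).
\end{equation}
\end{definition}

One should think of $Y(uv,wx)$ as the probability that $u\mapsto v$ and $w\mapsto x$. In particular, every permutation defines a pseudo-permutation. Note that $\tr Y=n$. Also, \eqref{eq:marginals} and nonnegativity give
\begin{equation}\label{eq:zeros}
Y(uv,wx)=0\quad\text{if exactly one of the equalities $u=w$ and $v=x$ holds.}
\end{equation}

A rational linear function can be minimised over pseudo-permutations, to within additive error $1$, in polynomial time. To see this, note that by \eqref{eq:marginals} every row of $Y$ lies in the space $L$ of matrices whose row and column sums are all equal. The average of $Y$ over all permutations has eigenvalues $1$ and $1/(n-1)$ on $L$, and its entries outside \eqref{eq:zeros} are at least $n^{-2}$. So, inside the affine space cut out by the equations, the feasible set contains a known ball of inverse-polynomial radius, and the ellipsoid method applies~\cite{GLS}.

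Given a pseudo-permutation $Y$, define a linear map $\Phi$ and a bilinear form $\mc E$ on $n\times n$ matrices by
\[\Phi(F)_{uw}=\sum_{v,x}Y(uv,wx)F_{vx},\qquad
\mc E(F,F')=\frac12\sum_{u,v,w,x}Y(uv,wx)(F_{uw}-F_{vx})(F'_{uw}-F'_{vx}).\]
The form $\mc E$ is positive semidefinite, and $\mc E(F):=\mc E(F,F)$ measures how far $Y$ is from preserving $F$. By \eqref{eq:marginals}, summing $Y(uv,wx)$ over $(v,x)$ or over $(u,w)$ gives $1$. Hence, writing $\Phi^*$ for the adjoint of $\Phi$,
\begin{equation}\label{eq:dirichlet}
\mc E(F,F')=\big\langle F,\,F'-\tfrac12(\Phi+\Phi^*)F'\big\rangle\qquad\text{and}\qquad\mc E(F)\le2\|F\|_\F^2.
\end{equation}

\section{Projecting the adjacency matrix}\label{sec:projection}

Let $\tau=\sqrt{\log n/\log(1/p)}$. Let $\mc C$ be the convex set of symmetric matrices which have operator norm at most $\sqrt d$ and whose entries have absolute value at most $\tau$. For a symmetric matrix $A$, let $\hat A$ be the point of $\mc C$ closest to $A$ in Frobenius norm.

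\begin{lemma}\label{lem:stable}
For every pseudo-permutation and every symmetric matrix $A$, we have $\mc E(\hat A)\le\mc E(A)$.
\end{lemma}
\begin{proof}
Since $Y$ is positive semidefinite, there are matrices $M_i$ with $Y(uv,wx)=\sum_iM_i(u,v)M_i(w,x)$. Thus $\Phi(F)=\sum_iM_iFM_i^{\mathsf T}$ and $\Phi^*(F)=\sum_iM_i^{\mathsf T}FM_i$. Both maps preserve symmetry and the positive semidefinite order, and by \eqref{eq:zeros} both fix the identity matrix. So neither increases the operator norm of a symmetric matrix. Also, each entry of $\Phi(F)$ or $\Phi^*(F)$ is a convex combination of entries of $F$.

It follows that $\frac12(\Phi+\Phi^*)\hat A\in\mc C$. Every $F\in\mc C$ satisfies $\langle A-\hat A,\hat A-F\rangle\ge0$, so \eqref{eq:dirichlet} gives $\mc E(A-\hat A,\hat A)\ge0$. By the Cauchy--Schwarz inequality, $\mc E(\hat A)\le\mc E(A,\hat A)\le\mc E(A)^{1/2}\mc E(\hat A)^{1/2}$.
\end{proof}

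Next we show that, after a random perturbation, the projection is as large as it could be up to a constant factor.

\begin{lemma}\label{lem:large}
There is an absolute constant $c_0>0$ with the following property. Suppose that $d\ge\log n$ and $p/2\le p_0\le p$. Let $G_0$ be any graph on $V$, let $R_0\sim\mb G(n,p_0)$, and let $A$ be the adjacency matrix of $G_0\triangle R_0$. Then whp $\|\hat A\|_\F^2\ge c_0dn$.
\end{lemma}
\begin{proof}
Take $c_0=1/(200(C_0^2+1))$. Call an outcome of $R_0$ \emph{typical} if it has at least $dn/5$ edges and $\|A-\mb EA\|\le2C_0\sqrt d$. Whp $R_0$ is typical, by Chebyshev's inequality and by \cref{thm:LR} applied separately to the added and the removed edges.

\step{Step 1: A small projection yields a decomposition.}
Suppose that $\|\hat A\|_\F^2<c_0dn$. The matrix $A-\hat A$ lies in the normal cone of $\mc C$ at $\hat A$. The set $\mc C$ is an intersection of two convex bodies with a common interior point, so this cone is the sum of their normal cones~\cite[Corollary~23.8.1]{Roc}. Therefore $A=\hat A+\Lambda+\Delta$ for symmetric matrices $\Lambda,\Delta$ with
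\[\langle\Lambda,\hat A\rangle=\sqrt d\sum_i|\lambda_i|,\qquad\langle\Delta,\hat A\rangle=\tau\sum_{u,w}|\Delta_{uw}|,\]
where $\lambda_1,\dots,\lambda_n$ are the eigenvalues of $\Lambda$.

Take an orthonormal eigenbasis of $\Lambda$. The first equation forces $|x^{\mathsf T}\hat Ax|=\sqrt d$ for each basis vector $x$ with nonzero eigenvalue. So $\Lambda$ has rank at most $\|\hat A\|_\F^2/d\le c_0n$. The second equation forces $|\hat A_{uw}|=\tau$ whenever $\Delta_{uw}\ne0$. So $\Delta$ has at most $s=c_0dn/\tau^2$ nonzero entries. Moreover $\tau\sum|\Delta_{uw}|\le\langle A,\hat A\rangle\le\tau n^2$, so these entries are at most $n^2$ in absolute value.

Round the entries of $\Delta$ towards zero to multiples of $1/n$, obtaining $\Delta'$. Then $\|\Delta-\Delta'\|_\F\le1$, so
\begin{equation}\label{eq:nonrigid}
A-\Delta'\text{ is within Frobenius distance $2\sqrt{c_0dn}$ of a matrix of rank at most $c_0n$.}
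\end{equation}
The number of possibilities for $\Delta'$ is at most $n^{6s}=p^{-6c_0dn}$.

\step{Step 2: Packing.}
Fix $\Delta'$, and let $\mc B$ be the set of typical outcomes satisfying \eqref{eq:nonrigid}. Let $F$ be the difference between the adjacency matrices arising from two outcomes in $\mc B$. Then $\|F\|\le4C_0\sqrt d$, and $F$ is within Frobenius distance $4\sqrt{c_0dn}$ of a matrix of rank at most $2c_0n$. Treating the $\lfloor2c_0n\rfloor$ largest singular values separately from the others, the Eckart--Young theorem gives
\[\|F\|_\F^2\le32c_0C_0^2dn+16c_0dn\le dn/5.\]
So any two outcomes in $\mc B$ differ in at most $dn/10$ edges.

If $\mc B$ is nonempty, fix one of its members, which has $m\ge dn/5$ edges. Every member of $\mc B$ contains at least $m/2$ of these edges. As $p\le1/16$, we obtain
\[\Pr[R_0\in\mc B]\le2^mp^{m/2}\le p^{m/4}\le p^{dn/20}.\]
Since $6c_0\le0.03$, a union bound over $\Delta'$ completes the proof.
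\end{proof}

\section{A spectral gap from random labels}\label{sec:gap}

This section involves no graphs. Its goal is the following proposition.

\begin{proposition}\label{prop:gap}
For all $\theta\in(0,1)$ and $K\ge1$ there is $\delta>0$ with the following property. Let $V'\subseteq V$, and let $S$ be a symmetric matrix indexed by $V'$, with $\|S\|\le1$ and with all entries at most $\theta/\sqrt{20\log n}$ in absolute value. Let $(\xi_u)_{u\in V'}$ be independent, finitely supported real random variables of variance at most $1$, such that $\Pr[\xi_u\in I]\le K|I|$ for every interval $I$ of length $|I|\ge\delta$. Then whp there is $W\subseteq V'$ with $|V'\setminus W|\le5\theta n$ such that
\[\|\mc P(S\otimes S)(\mc P+\mc D)\|=O(\theta).\]
Here $\mc D$ is the projection onto the pairs $(u,u)$ with $u\in W$, and $\mc P$ is the projection onto the pairs of distinct $u,v\in W$ with $|\xi_u-\xi_v|\le\delta$.
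\end{proposition}

\subsection{Reducing to small sets}
We first show that a random restriction of this type has small norm as soon as restrictions to small sets of vertices do.

\begin{lemma}\label{lem:fock}
Let $(\xi_u)_{u\in W}$ be a finite family of independent, finitely supported random variables. Let $\sim$ be a symmetric relation such that $\Pr[\xi_u\sim y]\le\theta^2$ for all $u$ and $y$. On $\mb R^{W\times W}$, let $\mc D$ be the projection onto the diagonal pairs, and let $\mc P$ be the projection onto the pairs of distinct $u,v$ with $\xi_u\sim\xi_v$. Let $T$ be a non-random operator with $\|T\|\le1$, let $\ell\ge1$ be an integer, and suppose that
\[\|\Pi_JT\Pi_J\|\le\beta\quad\text{and}\quad\|\Pi_JT\mc D\|\le\beta\qquad\text{for all $J\subseteq W$ with $|J|\le10\ell$.}\]
Then $\|\mc PT(\mc P+\mc D)\|\le e^2(3\theta+2\beta)$ with probability at least $1-|W|^2e^{-4\ell}$.
\end{lemma}
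\begin{proof}
Let $\mc H$ be the Hilbert space of $\mb R^{W\times W}$-valued functions of $(\xi_u)_{u\in W}$, with norm $(\mb E\|f\|_\F^2)^{1/2}$. The operators $T$, $\mc D$ and $\mc P$ act pointwise on $\mc H$, and the last two are orthogonal projections there.

Write $\mb E_u$ for averaging over $\xi_u$. Each $f\in\mc H$ has the orthogonal Efron--Stein decomposition $f=\sum_{J\subseteq W}f_J$, where $f_J=\prod_{u\in J}(1-\mb E_u)\prod_{u\notin J}\mb E_u\,f$ (see~\cite[Section~8.3]{OD}). The \emph{degree} of $f$ is the largest $|J|$ with $f_J\ne0$. Non-random operators act on each component $f_J$ separately, and $\mc P$ raises the degree by at most $2$. Define an orthogonal projection $Q$ on $\mc H$ by
\[Qf=\sum_J\Pi_Jf_J.\]

\step{Step 1: The range of $\mc P$ almost lies in the range of $Q$.}
For $u\ne v$, the $(u,v)$-coordinate of $(1-Q)f$ is the orthogonal sum of $g=\mb E_uf_{uv}$ and $h=(1-\mb E_u)\mb E_vf_{uv}$, where $f_{uv}$ is the $(u,v)$-coordinate of $f$. The function $g$ does not depend on $\xi_u$, so
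\[\mb E\big[\mathbf 1[\xi_u\sim\xi_v]\,g^2\big]\le\theta^2\,\mb Eg^2.\]
The same holds for $h$, which does not depend on $\xi_v$. Summing over coordinates and taking adjoints, we see that as operators on $\mc H$,
\begin{equation}\label{eq:angle}
\|\mc P(1-Q)\|=\|(1-Q)\mc P\|\le\sqrt2\,\theta.
\end{equation}

\step{Step 2: A bound on low-degree functions.}
Let $N=\mc PT(\mc P+\mc D)$, and let $f$ have degree at most $8\ell$. We have
\[Nf=\mc P(1-Q)T(\mc P+\mc D)f+\mc PQT(1-Q)\mc Pf+\mc P(QTQ)\mc Pf+\mc P(QT\mc D)f.\]
By \eqref{eq:angle}, the first two terms each have norm at most $\sqrt2\,\theta\|f\|$. On the component indexed by $J$, the operators $QTQ$ and $QT\mc D$ act as $\Pi_JT\Pi_J$ and $\Pi_JT\mc D$. Both $f$ and $\mc Pf$ have degree at most $10\ell$, so the last two terms each have norm at most $\beta\|f\|$. Thus $\|NL\|\le3\theta+2\beta$, where $L$ is the orthogonal projection onto the functions of degree at most $8\ell$.

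\step{Step 3: Moments.}
Each of $N$ and $N^*$ raises the degree by at most $4$. So for a constant function $f$ we have $(N^*N)^\ell f=(LN^*NL)^\ell f$. Let $f$ range over the $|W|^2$ standard basis vectors. Now viewing $N$ as a random matrix, we obtain
\[\mb E\|N\|^{2\ell}\le\mb E\tr(N^{\mathsf T}N)^\ell=\sum_f\langle f,(N^*N)^\ell f\rangle_{\mc H}\le|W|^2(3\theta+2\beta)^{2\ell}.\]
The result follows from Markov's inequality.
\end{proof}

\subsection{Two levels of labels}
If the entries of $S$ were $O(\theta/\log n)$, then \cref{prop:gap} would follow directly from \cref{lem:fock} with $\ell=\lceil\log n\rceil$. Under our weaker assumption, $S$ may have submatrices on $O(\log n)$ vertices with norm close to $1$. We use a coarse version of the labels to neutralise these, and then apply \cref{lem:fock} to the randomness that remains.

\begin{proof}[Proof of \cref{prop:gap}]
Put $\ell=\lceil\log n\rceil$ and $k=10\ell$. Let $\eta$ be the largest absolute value of an entry of $S$, so that $k\eta^2\le\theta^2$. Write $T=S\otimes S$, and let $\mc D_0$ be the projection onto all diagonal pairs. For every vector $x$ we have $\|\Pi_JT\operatorname{diag}(x)\|_\F\le\sqrt{|J|}\,\eta\|x\|$, since the rows of $S\operatorname{diag}(x)$ have norm at most $\eta\|x\|$. Hence
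\begin{equation}\label{eq:diag}
\|\Pi_JT\mc D_0\|\le\theta\qquad\text{whenever }|J|\le k.
\end{equation}

\step{Step 1: Colours.}
Divide $\mb R$ into half-open intervals of length $\theta^2/K$, and let the \emph{colour} of $u$ be the interval containing $\xi_u$. Put $m=2K\theta^{-5/2}+2$ and $\delta=\theta^3/(4Km)$. Each vertex takes each colour with probability at most $\theta^2$. By Chebyshev's inequality, for each $u$ there is a set of at most $m$ consecutive colours which contains the colour of $u$ with probability at least $1-\theta$.

Call $u$ \emph{rare} if it takes a colour that has probability less than $\theta/m$ for $u$. This happens with probability at most $2\theta$. Call $u$ \emph{borderline} if $\xi_u$ is within $\delta$ of an endpoint of its colour. This happens with probability at most $\theta+2K\delta(m+1)\le2\theta$. By independence, whp at most $4.5\theta n$ vertices are rare or borderline.

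Let $\mc P_1$ be the projection onto the pairs of vertices of equal colour, including the diagonal pairs. For $J\subseteq V'$, put $\Psi_J=\Pi_J\mc P_1T\mc P_1\Pi_J$.

\step{Step 2: Good vertices.}
Let $\Gamma$ be the non-random graph in which distinct $u,w$ are adjacent when $|S_{uw}|\ge\theta/k$. The rows of $S$ have norm at most $1$, so $\Gamma$ has maximum degree at most $(k/\theta)^2$. Let $r=\lceil\log k\rceil$, and let $V_u$ be the ball of radius $r$ around $u$ in $\Gamma$. Then $|V_u|\le\exp(O_\theta(\log^2k))$.

Apply \cref{lem:fock} to the colours on $V_u$, with equality as the relation, with the operator $S_{V_u}\otimes S_{V_u}$, and with $\lfloor\sqrt k/10\rfloor$ in place of $\ell$. We may take $\beta=\theta$, by \eqref{eq:diag} and because $\|S_J\|^2\le(|J|\eta)^2\le\theta$ when $|J|\le\sqrt k$. With probability $1-\exp(O_\theta(\log^2k)-\Omega(\sqrt k))=1-o(1)$, we get
\[\|(\mc P_1-\mc D_0)\Psi_{V_u}\|\le5e^2\theta.\]
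Call $u$ \emph{good} if this inequality holds. By Markov's inequality, whp all but $o(n)$ vertices are good.

The operator $\Psi_{V_u}$ is self-adjoint. So for good $u$, it differs from $\mc D_0\Psi_{V_u}\mc D_0$ by $O(\theta)$ in norm. Together with \eqref{eq:diag}, this shows that
\begin{equation}\label{eq:local}
\|\Psi_J\|=O(\theta)\qquad\text{whenever $u$ is good, $J\subseteq V_u$ and $|J|\le k$.}
\end{equation}

\step{Step 3: From local sets to all small sets.}
We claim that $\|\Psi_J\|=O(\theta)$ for every set $J$ of at most $k$ good vertices.

Let $\tilde S$ be obtained from $S$ by replacing the entries of absolute value less than $\theta/k$ by zero, and define $\tilde\Psi_J$ from $\tilde S$ as before. For $|J|\le k$ we have $\|S_J-\tilde S_J\|\le\theta$, and hence $\|\Psi_J-\tilde\Psi_J\|\le3\theta$. If $P_i$ is the projection of $\mb R^J$ onto the vertices of colour $i$, then
\[\tilde\Psi_J=\sum_{i,j}(P_i\tilde S_JP_j)\otimes(P_i\tilde S_JP_j).\]
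So $\tilde\Psi_J^r=\sum_\alpha M_\alpha\otimes M_\alpha$, where each $M_\alpha$ is a product of $r$ matrices of the form $P_i\tilde S_JP_j$. As $\tilde\Psi_J$ is self-adjoint,
\[\|\tilde\Psi_J\|^r\le\sum_\alpha\|M_\alpha\|_\F^2=\sum_{u\in J}\tr\tilde\Psi_J^r(e_ue_u^{\mathsf T}).\]
Every factor of $M_\alpha$ moves the support of a vector by at most one step in $\Gamma$. So the term indexed by $u$ does not change if we replace $J$ by $J\cap V_u$, and it is therefore at most $\sqrt k\,\|\tilde\Psi_{J\cap V_u}\|^r$. By \eqref{eq:local},
\[\|\tilde\Psi_J\|\le k^{3/(2r)}\max_{u\in J}\|\tilde\Psi_{J\cap V_u}\|=O(\theta),\]
which proves the claim.

\step{Step 4: Using the remaining randomness.}
Condition on all the colours. They determine $\mc P_1$, and also the set $W_1$ of vertices that are good and not rare. The labels remain independent, and for $u\in W_1$ and $y\in\mb R$ the conditional probability that $|\xi_u-y|\le\delta$ is at most $2K\delta m/\theta\le\theta^2$.

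Apply \cref{lem:fock} on $W_1$ with the relation $|x-y|\le\delta$, the operator $\Psi_{W_1}$ and $\ell=\lceil\log n\rceil$. By Step~3 and \eqref{eq:diag} we may take $\beta=O(\theta)$. The conclusion of the lemma then holds with probability at least $1-n^{-2}$.

Finally, let $W$ be the set of vertices in $W_1$ that are not borderline, and restrict this conclusion to $W\times W$. With $\mc P$ and $\mc D$ as in the proposition, we get $\|\mc P\mc P_1T\mc P_1(\mc P+\mc D)\|=O(\theta)$. Two vertices of $W$ whose labels differ by at most $\delta$ have the same colour, so the factors $\mc P_1$ can be omitted. Whp $|V'\setminus W|\le5\theta n$, as required.
\end{proof}

\section{Recovering almost all vertices}\label{sec:almost}

We now show that a randomly perturbed graph has no nontrivial approximate symmetries, even fractional ones.

\begin{proposition}\label{prop:rigid}
For every $\gamma>0$ there are $C,\eps>0$ with the following property. Let $d\ge C\log n$, let $G_0$ be any graph on $V$, let $R\sim\mb G(n,p)$, and let $A$ be the adjacency matrix of $G=G_0\triangle R$. Then whp every pseudo-permutation satisfying
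\begin{equation}\label{eq:hyp}
\mc E(A)\le\eps dn\qquad\text{and}\qquad\sum_{u,v}X(u,v)\,\mathbf 1\big[|\deg_G(u)-\deg_G(v)|>\eps\sqrt d\big]\le\eps n
\end{equation}
has $\tr X\ge(1-\gamma)n$.
\end{proposition}
\begin{proof}
We choose $\theta$ small in terms of $\gamma$, and then $\eps\le\theta^2$ small and $C$ large in terms of $\theta$.

\step{Step 1: Sprinkling.}
Write $R=R_0\triangle R_1$, where $R_1\sim\mb G(n,\theta p)$ and $R_0\sim\mb G(n,p_0)$ are independent and $p_0=(1-\theta)p/(1-2\theta p)\in[p/2,p]$. Reveal $R_0$, let $A_0$ be the adjacency matrix of $G_0\triangle R_0$, and put $S=\hat A_0/\sqrt d$. Then $\|S\|\le1$. By considering the cases $p\le n^{-1/2}$ and $p>n^{-1/2}$ separately, we see that
\[S_{uw}^2\le\frac{\log n}{d\log(1/p)}\le\frac2{C\log n}\le\frac{\theta^2}{20\log n}.\]
By \cref{lem:large}, we may assume that $\|S\|_\F^2\ge c_0n$. Let $s_u=\sum_wS_{uw}^2\le1$. Then the set $U=\{u:s_u\ge c_0/2\}$ has at least $c_0n/2$ elements.

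Both $S$ and $U$ are determined by $R_0$. So whp the conclusion of \cref{lem:separation} holds for the base graph $G_0\triangle R_0$, the set $U$ and the perturbation $R_1$, with $q=\theta p$. Let $\nu$ denote the corresponding weights. In particular, $R_1$ has maximum degree at most $2\theta d$.

\step{Step 2: Degrees as labels.}
Let $V'$ be obtained from $V$ by removing $\lceil\theta n\rceil$ fixed vertices. Condition on $R_0$, and on all of $R_1$ except the edges between $V'$ and $V\setminus V'$. The variables $\xi_u=\deg_G(u)/\sqrt d$, for $u\in V'$, are then independent. Each $\deg_G(u)$ is a constant plus a sum of independent Bernoulli variables, with variance between $\theta^2d/2$ and $d$. By \eqref{eq:LO} there is $K=O(1/\theta)$ such that $\Pr[\xi_u\in I]\le K|I|$ whenever $|I|\ge1/\sqrt d$.

Thus \cref{prop:gap} applies to $S_{V'}$. Let $\delta$, $W$, $\mc P$ and $\mc D$ be as it provides, and take $\eps\le\delta$. Writing $T=S\otimes S$, whp we have
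\begin{equation}\label{eq:gap}
|V\setminus W|\le7\theta n\qquad\text{and}\qquad\|\mc PT(\mc P+\mc D)\|=O(\theta).
\end{equation}
The rest of the argument is deterministic. Fix a pseudo-permutation $Y$ satisfying \eqref{eq:hyp}, and put $t_u=1-X(u,u)$.

\step{Step 3: The vertices of $U$ are almost fixed.}
We have $\|A-A_0\|_\F^2\le2\theta dn$. So by \cref{lem:stable} and \eqref{eq:dirichlet},
\[d\,\mc E(S)\le\mc E(A_0)\le2\mc E(A)+4\|A-A_0\|_\F^2=O(\theta)dn.\]
Using \eqref{eq:dirichlet} again,
\begin{equation}\label{eq:lower}
\tr(YT)=\langle S,\Phi S\rangle=\|S\|_\F^2-\mc E(S)\ge\sum_us_u-O(\theta)n.
\end{equation}

Let $\mc F=1-\mc P-\mc D$. This is the projection onto the pairs that either involve a vertex outside $W$ or have labels more than $\delta$ apart. Hence $\tr(Y\mc F)\le2|V\setminus W|+\eps n=O(\theta)n$. Now decompose
\[T=\mc DT\mc D+\mc PT(\mc P+\mc D)+\mc DT\mc P+\mc FT+(1-\mc F)T\mc F.\]
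Recall that $Y$ is positive semidefinite with trace $n$. By \eqref{eq:gap}, the second and third terms contribute $O(\theta)n$ to $\tr(YT)$. By the Cauchy--Schwarz inequality, each of the last two contributes at most $(n\tr(Y\mc F))^{1/2}=O(\sqrt\theta)n$. The first contributes
\[\sum_{u,w\in W}Y(uu,ww)S_{uw}^2\le\sum_uX(u,u)s_u.\]
Comparing with \eqref{eq:lower} gives $\sum_ut_us_u=O(\sqrt\theta)n$, and therefore
\begin{equation}\label{eq:U}
\sum_{u\in U}t_u=O(\sqrt\theta)n.
\end{equation}

\step{Step 4: Spreading to all vertices.}
In the definition of $\mc E(A)$, keep only the terms with $v\ne u$ and $x=w\in U$. Since $\nu\le2$, this gives
\[4\mc E(A)\ge\sum_u\sum_{v\ne u}\sum_{w\in U}\nu(u,w)\,|A_{uw}-A_{vw}|\,Y(uv,ww).\]
Substitute $Y(uv,ww)=X(u,v)-\sum_{x\ne w}Y(uv,wx)$. By \cref{lem:separation}, the terms $X(u,v)$ contribute at least $\frac15\theta p|U|\sum_ut_u$. Since $\sum_v\sum_{x\ne w}Y(uv,wx)=t_w$, the subtracted terms total at most
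\[\sum_{w\in U}t_w\sum_u\nu(u,w)\le3\theta d\sum_{w\in U}t_w.\]
It follows that
\[\frac{c_0\theta d}{10}\sum_ut_u\le4\eps dn+3\theta d\sum_{w\in U}t_w.\]
By \eqref{eq:U} and the inequality $\eps\le\theta^2$, we conclude that $\sum_ut_u=O(\sqrt\theta)n$. This is at most $\gamma n$ when $\theta$ is small enough.
\end{proof}

\begin{proof}[Proof of \cref{thm:almost}]
Let $C$ and $4\eps$ be the constants given by \cref{prop:rigid} for $\gamma/2$, with $\eps$ rational. Let $A$ and $B$ be the adjacency matrices of $G$ and $H$. The algorithm finds a pseudo-permutation that minimises
\begin{equation}\label{eq:cost}
\frac12\sum_{u,v,w,x}Y(uv,wx)\,|A_{uw}-B_{vx}|+d\sum_{u,v}X(u,v)\,\mathbf 1\big[|\deg_G(u)-\deg_H(v)|>\eps\sqrt d\big]
\end{equation}
to within additive error $1$. It then sends each $u$ to a vertex $v$ that maximises $X(u,v)$.

For the analysis, rename the vertices of $H$ so that $\pi$ is the identity. By \textbf{A1} and \textbf{A2}, the identity has cost at most $2\eps dn$ in \eqref{eq:cost}. So our $Y$ has cost at most $3\eps dn$. The inequality $(A_{uw}-A_{vx})^2\le|A_{uw}-B_{vx}|+|B_{vx}-A_{vx}|$ and \textbf{A1} give $\mc E(A)\le4\eps dn$. Similarly, \textbf{A2} shows that $X$ has mass at most $4\eps n$ on the pairs with $|\deg_G(u)-\deg_G(v)|>2\eps\sqrt d$.

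Whp $G$ satisfies the conclusion of \cref{prop:rigid}, an event which does not involve $H$. In that case $\tr X\ge(1-\gamma/2)n$. So $X(u,u)>1/2$ for all but at most $\gamma n$ vertices $u$, and these vertices are matched correctly.
\end{proof}

\section{Exact recovery}\label{sec:exact}

Let $A$ and $B$ be the adjacency matrices of $G$ and $H$, and let $\sigma:V\to V$ be any map. Consider the following linear program. Its variables are a nonnegative matrix $X$ with row sums $1$, and nonnegative numbers $(z_w)_{w\in V}$. We minimise $\sum_wz_w$ subject to
\begin{equation}\label{eq:LP}
\sum_w\Big(\sum_vX(u,v)\,|A_{uw}-B_{v\sigma(w)}|-z_w\Big)_+\le\eps d\qquad\text{for all }u\in V,
\end{equation}
where $y_+=\max\{y,0\}$. The number $z_w$ measures how much we distrust $\sigma(w)$. Given an optimal solution, let $\sigma'(u)$ be a vertex $v$ that maximises $X(u,v)$.

\begin{lemma}\label{lem:cleanup}
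Let $\eps\le1/400$ and $d\ge200\log n$, let $G_0$ be any graph on $V$, and let $R\sim\mb G(n,p)$. Then whp $G=G_0\triangle R$ has the following property. Suppose that $G\triangle\pi^{-1}(H)$ has maximum degree at most $\eps d$, and that $\sigma$ disagrees with $\pi$ on a set $D$ of at most $10^{-5}n$ vertices. Then $\sigma'$ disagrees with $\pi$ on at most $|D|/2$ vertices.
\end{lemma}
\begin{proof}
Let $M$ be the adjacency matrix of $R$. Whp $\|M-\mb EM\|\le C_0\sqrt d$, and the conclusion of \cref{lem:separation} holds with $q=p$ and $U=V$. Assume both, and again take $\pi$ to be the identity.

The identity matrix, together with the indicator of $D$, is feasible for \eqref{eq:LP}. So the optimal solution has $\sum_wz_w\le|D|$, and the set $D^*=D\cup\{w:z_w>1/100\}$ satisfies $|D^*|\le101|D|\le n/100$.

Suppose that $\sigma'(u)\ne u$, so that $X(u,u)\le1/2$. Put $f(w)=\sum_vX(u,v)|A_{uw}-A_{vw}|\in[0,1]$. By \cref{lem:separation},
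\[\sum_w\nu(u,w)f(w)\ge d/10.\]
On the other hand, each row of $A$ differs from the same row of $B$ in at most $\eps d$ places. So \eqref{eq:LP} gives $\sum_{w\notin D^*}(f(w)-1/100)_+\le2\eps d$. Recalling that $\nu\le2$ and $\sum_w\nu(u,w)\le3d$, we deduce that
\[\sum_w\nu(u,w)f(w)\le p|D^*|+(M\mathbf 1_{D^*})_u+3d/100+4\eps d\le(M\mathbf 1_{D^*})_u+d/20.\]
Thus $(M\mathbf 1_{D^*})_u\ge d/20$, and so $((M-\mb EM)\mathbf 1_{D^*})_u\ge d/25$. The number of vertices $u$ with this last property is at most
\[\frac{\|M-\mb EM\|^2\,|D^*|}{(d/25)^2}=O(|D|/d),\]
which is at most $|D|/2$ for large $n$.
\end{proof}

\begin{proof}[Proof of \cref{thm:exact}]
Take $C\ge200$ and $\eps\le1/400$ such that \cref{thm:almost} holds with $\gamma=10^{-5}$. Run the algorithm of that theorem to obtain a map $\sigma$, and then replace $\sigma$ by $\sigma'$ a total of $\lceil\log_2n\rceil$ times. By \cref{lem:cleanup}, whp the result is $\pi$, simultaneously for all uniform copies $H$.
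\end{proof}

\begin{proof}[Proof of \cref{thm:random}]
Let $\eps$ be the constant from \cref{thm:exact}, and put $\eps'=\eps^3/(4C_0^2+4)$. We show that if $\rho\ge1-\eps'$ and $\eps'd\ge10\log n$, then whp $H$ is a uniform $(\eps,d)$-copy of $G$ via $\pi$. This suffices, by \cref{thm:exact}. As usual, take $\pi$ to be the identity.

Whatever its status in $G_0$, each pair is an edge of $G$ but not of $H$ with probability $p(1-p)(1-\rho)\le\eps'p$. It is an edge of $H$ but not of $G$ with the same probability. By the Chernoff bound, whp $G\triangle H$ has maximum degree at most $4\eps'd\le\eps d$, which also gives \textbf{A1}.

The matrix $A-B$ is the difference of the adjacency matrices of these two sparse random graphs, and they have equal expectations. So \cref{thm:LR} gives $\|A-B\|\le2C_0\sqrt{\eps'd}$ whp. In that case
\[\sum_u(\deg_G(u)-\deg_H(u))^2=\|(A-B)\mathbf 1\|^2\le4C_0^2\eps'dn\le\eps^3dn,\]
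and \textbf{A2} follows.
\end{proof}

\begin{remark}
The degrees of $H$ enter \eqref{eq:cost} only as estimates for the degrees of $G$. Our proofs work unchanged if other known numbers $b_v$ replace $\deg_H(v)$ in both \eqref{eq:cost} and \textbf{A2}. For instance, suppose that $H$ is obtained from $\pi(G)$ by flipping every pair independently, with a known probability $q$ that is at most a small constant times $p$. Then $b_v=(\deg_H(v)-q(n-1))/(1-2q)$ is an unbiased estimate, and the argument above again yields exact recovery.
\end{remark}

\end{document}
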